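\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fr}{Fr}
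\DeclareMathOperator{\Bun}{Bun}

\begin{document}

\title[Hecke eigenvalues and Galois parameters]{Hecke eigenvalues, Weil index, and Galois parameters for curves over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach Galois data to every locally integrable Hecke eigenfunction for $GL_n$ on a curve over a non-archimedean local field of residue characteristic $p>n$, and express the eigenvalues in terms of these data. For curves with good reduction we also show that cusp forms on the special fibre lift isometrically to square integrable half-densities.
\end{abstract}

\maketitle

\section{Introduction.}

Adeles on surfaces go back to A. Parshin \cite{P}, and their harmonic analysis was developed by D. Osipov and Parshin \cite{OP}. D. Liu and Y. Zhu \cite{LZ} carried the Weil index and its product formula over to this setting. One motivation for such works is a theory of automorphic forms in dimension two, with a reciprocity law of the kind envisaged by M. Kapranov \cite{K}. For a curve $C$ over a local field $k$, the automorphic side of such a theory is available. Hecke operators $T^r_x$, indexed by the closed points $x\in C$, act on half-densities on the moduli space of rank $n$ bundles \cite{Ko,EFK}. For $k=\mathbb C$ their spectrum was predicted in \cite{EFK} to consist of opers with real monodromy. For non-archimedean $k$, A. Braverman and D. Kazhdan \cite[\S1.2]{BK} posed the problem of relating the spectrum to Galois data of any kind.

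The earlier work on this problem treats special parts of the spectrum. When $C$ has good reduction, automorphic functions on the special fibre and on its thickenings can be lifted to $C$ \cite{BK,BKPW}. That the lift of a cusp form on the special fibre is a nonzero square integrable half-density was left as a conjecture \cite[Conjecture 5.10]{BK}. The first thickening was analysed by the orbit method in \cite{BKP,KP1,Wo}, where Hitchin fibres appear. For the projective line with marked points see \cite{BK2,KP2}.

Here we treat all eigenfunctions, on curves with arbitrary reduction, when the residue characteristic $p$ exceeds $n$. Let $Z$ be any component of the special fibre of any regular model of $C$. To an eigenfunction we attach a finite cover $\Sigma\to C$ with a rational function $\lambda$, a character $\chi$ of the idele class group of $\Sigma$ along $Z$, and an $\ell$-adic local system $\sigma$ on a dense open part of the reduced preimage of $Z$. If $n_\alpha$ is the rank of $\sigma$ on the sheet $\alpha$, then $\sum n_\alpha=n$. For every $x$ whose closure meets $Z$ transversally outside a certain finite set, the eigenvalue of $T^1_x$ is
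\begin{equation}\label{intro}
\beta_1(x)=q_x^{-\frac{n-1}2}\sum_{\alpha}\ \prod_{\alpha'\ne\alpha}|\lambda(\alpha)-\lambda(\alpha')|^{-n_{\alpha'}/2}\cdot\chi(\alpha)\,\tr\sigma(\Fr_\alpha).
\end{equation}
The sum is over the $k(x)$-rational points of $\Sigma$ above $x$, and the product is over the other geometric points. Theorem \ref{main} gives the eigenvalues of all the $T^r_x$. When $\Sigma=C$, the formula is that of Drinfeld and Lafforgue, up to a twist. When all $n_\alpha=1$, it is a sum over the fixed sheets of a cover, like the character of a 2-representation, in agreement with the philosophy of \cite{K}. In general the two structures are mixed, and $\Sigma$ may be disconnected or ramified along $Z$.

The only analytic hypothesis is that the eigenfunction is locally integrable on the moduli stack. We prove this for every square integrable half-density when $C$ has good reduction. For arbitrary $C$ we deduce it from the boundedness of the Hecke operators, which is part of the conjecture of \cite{EFK}. For good reduction we also show that the lift of cusp forms is isometric (Theorem \ref{L2}), which gives the non-vanishing predicted in \cite{BK} for $GL_n$. We do not determine exactly which parameters occur, nor the multiplicities, nor the eigenvalues above the exceptional points of $Z$.

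Our method is a global version of the theory of types for tame $p$-adic groups. The groups and characters that we use are modelled on those of R. Howe \cite{Ho} and J.-K. Yu \cite{Y}, and the search for them follows A. Moy and G. Prasad \cite{MP} and J. Fintzen \cite{F}. In our case the residue field is the function field of $Z$. Isotypic vectors become Fourier coefficients on the adeles along $Z$, and representations of finite groups become automorphic forms over function fields. The product formula for the Weil index is what makes the last step possible.

The paper is arranged as follows. Section \ref{s2} recalls the Hecke operators and introduces the Fourier coefficients. In Section \ref{s3} we linearize a Weil representation. In Section \ref{s4} we show that every nonzero half-density has a nonzero Fourier coefficient of a special form. The main theorem is proved in Section \ref{s5}, and Section \ref{s6} deals with square integrable half-densities.

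\section{Hecke operators and adeles along a curve}\label{s2}

Throughout, $k$ is a non-archimedean local field with ring of integers $O$, uniformizer $\varpi$ and residue field $\mathbb F_q$ of characteristic $p$. The curve $C$ is smooth, projective and geometrically connected of genus $g\ge2$, and $F=k(C)$. We assume $2\le n<p$, and fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ with $\ell\neq p$.

\subsection{Reminder of Hecke operators}
Let $\Bun$ be the stack of rank $n$ bundles on $C$, and put $\Delta(E)=\det R\Gamma(C,\End E)$. On the moduli space of stable bundles this is the canonical bundle. A {\bf half-density} is a measurable section $\Psi$ of $|\Delta|^{1/2}$ on the analytic manifold of stable bundles on $C$, of all degrees, up to null sets. It is {\bf locally integrable} if its pull-back to $Y(k)$ is locally integrable for every smooth morphism $Y\to\Bun$ from a variety.

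Let $x\in C$ be a closed point with local equation $\tau$. For a subspace $S\subset E_x$ of codimension $r$, let $E_S\subset E$ be the subsheaf of sections with value in $S$. The quotients of $\End E$ and $\End E_S$ by their intersection are $\mathcal T=\Hom(S,E_x/S)$ and $\tau^{-1}\mathcal T^*$. Hence $|\Delta(E_S)|^{1/2}=|\Delta(E)|^{1/2}\otimes|\det\mathcal T^*|$, and the Hecke operator
\[
T^r_x\Psi(E)=\int_S\Psi(E_S)
\]
is an integral of a density over a Grassmannian \cite{EFK}. The Haar measure of $k(x)$ gives volume $1$ to its ring of integers $O_x$.

Let $\cX$ be a regular projective model of $C$ over $O$. The set $\fB$ of isomorphism classes of rank $n$ bundles on $\cX$ is the projective limit of the sets of classes modulo $\varpi^N$. We give the fibre over $\cE_N$ the mass $q^{-Nn^2(g-1)}/|\mathrm{Aut}\,\cE_N|$. A generator of $\det R\Gamma(\cX,\End\cE)$ defines a positive vector $\nu_\cE\in|\Delta(\cE_k)|^{1/2}$.

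The stack of bundles on $\cX$ is locally the quotient of a smooth $O$-scheme by a general linear group. The usual comparison of point counts with volume forms therefore gives the following facts (cf. \cite{BKPW}). Almost all $\cE\in\fB$ have stable generic fibre. On these, $\cE\mapsto\cE_k$ is a local isomorphism to the moduli space, and the measure is a constant multiple of $\nu_\cE^2$. Every bundle on $C$ extends to $\cX$, so $\Psi$ is locally integrable if and only if the function $u(\cE)=\Psi(\cE_k)/\nu_\cE$ is locally integrable on $\fB$.

Fix an irreducible component $Z$ of the special fibre. We call $x$ {\bf transversal} at $v\in Z$ if $v$ lies on the closure of $x$ and on no other component, and local equations $\tau,\pi$ of this closure and of $Z$ generate the maximal ideal of $\hat\cO_v=\hat\cO_{\cX,v}$. Then $O_x=\hat\cO_v/\tau$, and its residue field $k(v)$ has $q_x=q_v$ elements. We always normalize $T^r_x$ by such a $\tau$. The computation of determinants above is then valid over $O$, so
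\begin{equation}\label{hecke}
T^r_xu(\cE)=\int_S u(\cE_S)\,dS,
\end{equation}
where $dS$ is the canonical measure on the Grassmannian of the $O_x$-lattice $\cE/\tau\cE$.

An {\bf eigenfunction} is a locally integrable $\Psi\ne0$ such that $T^r_x\Psi=\beta_r(x)\Psi$ for all transversal $x$ and $1\le r\le n$.

\subsection{Fourier coefficients}
Let $\hat F$ be the completion of $F$ at $Z$. Let $R$ be its ring of integers, $\pi\in F$ a uniformizer with $\val\pi=1$, and $K=R/\pi$ the function field of $Z$. Let $\A$ be the projective limit of the adele rings of the thickened curves $NZ$. Thus $\A/\pi\A=\A_K$, and $\A[1/\pi]$ has a filtration with locally compact subquotients, as in \cite{OP,LZ}. For a finite $R$-module $\fa$ put $\fa(\A)=\fa\otimes_R\A$. Fix a nontrivial character $\psi$ of $\A_K/K$, and regard it also as a character of $\A$.

Put $V=\hat F^n$ and $\fg=\End V$. Let $X$ be the set of classes of bundles on $C$ equipped with a basis over the completion of $F$ at each component of the special fibre. A lattice $\Lambda\subset V$, together with the standard lattices at the other components, extends the bundle of $\xi\in X$ to a reflexive, hence locally free, sheaf $\cE_{\xi,\Lambda}$ on $\cX$. In the adelic description of bundles, $GL(\Lambda(\A))$ acts on $X$ by changing the gluing of the completed stalks of $\cE_{\xi,\Lambda}$ to the generic stalk. Its stabilizers are open modulo each $\pi^N$, and it commutes with the modifications at $x$. For two lattices the actions agree on the intersection of the two groups.

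Put $u_\Lambda(\xi)=u(\cE_{\xi,\Lambda})$, so that $u_{\gamma\Lambda}(\gamma\xi)=u_\Lambda(\xi)$ for $\gamma\in GL(V)$. If $\cE,\cE'$ are the models given by $\Lambda,\Lambda'$, and $\mathcal P=\End\cE\cap\End\cE'$, then
\begin{equation}\label{ratio}
\nu_{\cE'}/\nu_\cE=q^{(\chi(\End\cE'/\mathcal P)-\chi(\End\cE/\mathcal P))/2},
\end{equation}
where $\chi$ is the Euler characteristic over $\mathbb F_q$. Under an adelic element that preserves both lattices, this ratio is multiplied by a product of powers of the moduli of its action on the two quotients.

Let $\Psi\ne0$ be locally integrable. If the special fibre has other components, we replace $u_\Lambda$ once and for all by its average over a principal congruence subgroup at those components, modulo rational points. We take the subgroup so small that the average is nonzero.

A {\bf norm} on $V$ is a function $y$ such that $y(\sum c_je_j)=\min(\val c_j+y(e_j))$ for some basis, which is called orthogonal. The depth of an endomorphism is the least amount by which it raises $y$. We write $\fg_{y,t}$ and $\fg_{y,t+}$ for the endomorphisms of depth $\ge t$ and $>t$, and $\gr_t\fg$ for their quotient. The same notation is used for subspaces of $\fg$.

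A {\bf pair} $(H,\theta)$ consists of a group $H=1+\fh$ and a continuous character $\theta$ of $H(\A)=1+\fh(\A)$. Here $\fh$ is a lattice of $\fg$, closed under multiplication and contained in some $\fg_{y,0+}$. The character is trivial on $H$ and on $1+\pi^N\fh(\A)$ for some $N$. The space $H\backslash H(\A)$ is compact, since it is filtered by copies of $\A_K/K$. For a lattice $\Lambda$ fixed by $H$, put
\[
u_{H,\theta}(\xi)=\int_{H\backslash H(\A)}u_\Lambda(h\xi)\,\overline{\theta(h)}\,dh .
\]
The image in $\fB$ of the measure used here has a locally constant density with compact support. So the integral converges for every $\xi$. If $\Psi$ is an eigenfunction, then $u_{H,\theta}$ is an eigenfunction of (\ref{hecke}) at every point, with the same eigenvalues. We say that $(H,\theta)$ {\bf occurs} if $u_{H,\theta}\ne0$. By local integrability, $(1+\pi^N\End\Lambda,1)$ occurs for large $N$.

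\begin{lemma}\label{rules}
(1) Occurrence is independent of $\Lambda$, and is preserved under conjugation by $GL(V)$.

(2) If $(H',\theta')$ occurs and $H\subset H'$, then $(H,\theta')$ occurs.

(3) Let $(H',\theta')$ be a pair, and suppose $\fh'\fh'+\pi\fh'\subset\fh\subset\fh'$. If $(H,\theta')$ occurs, then $(H',\theta'\kappa)$ occurs for some character $\kappa$ of $(\fh'/\fh)(\A)$ trivial on $\fh'/\fh$.
\end{lemma}

\begin{proof}
The group $H(\A)$ acts unipotently on the quotients in (\ref{ratio}), so it preserves that ratio. This gives (1). If $\fh$ is an ideal of $\fh'$, then $u_{H',\theta'}$ is an average of translates of $u_{H,\theta'}$. The chain $\fh+\fh'^j$ reduces (2) to this case. Part (3) is Fourier expansion on a compact abelian group.
\end{proof}

\subsection{Automorphic forms over function fields}
We shall use the following consequence of the Langlands correspondence over function fields.

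\begin{lemma}\label{laff}
Let $M=\prod_b GL_{n_b}(K_b)$, where the $K_b$ are finite separable extensions of $K$. Let $\Phi\ne0$ be a function on $M\backslash M(\A_K)$, right invariant under a compact open subgroup. Let $I$ be its annihilator in the spherical Hecke algebra outside a large finite set of places. Then some character of this algebra vanishes on $I$ and has as Satake parameters the Frobenius classes of semisimple $n_b$-dimensional $\ell$-adic representations of the Weil groups of the $K_b$.
\end{lemma}

\begin{proof}
Take a parabolic subgroup, minimal among those along which $\Phi$ has a nonzero constant term. After a translation at the finite set of places, this constant term is a nonzero cuspidal function on the Levi factor, killed by the image of $I$ under the Satake transform. It defines a nonzero functional on the space $\mathcal C$ of compactly supported cusp forms of some fixed level.

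By Harder's theorem \cite{Ha}, $\mathcal C$ is finitely generated over the group algebra of a lattice in the centre. So the centre and the spherical Hecke operators act through a finitely generated commutative algebra. For the transposed action we have $I\mathcal C\ne\mathcal C$. The Nullstellensatz then gives a cuspidal eigenform on the Levi factor whose eigenvalues kill $I$. By L. Lafforgue's theorem \cite{La}, its Satake parameters come from irreducible $\ell$-adic representations. We take their direct sums.
\end{proof}

\section{Weil index and a Weil representation}\label{s3}

Let $\fm=\prod_b\End_{K_b}(V_b)$, where the $K_b/K$ are finite separable, and let $M=\fm^\times$. Let $W$ be a finite-dimensional $\fm$-bimodule with a symplectic $K$-form such that
\begin{equation}\label{bimod}
\la aYa',Y'\ra=\la Y,a'Y'a\ra\qquad(a,a'\in\fm).
\end{equation}
Then $M$ acts symplectically by conjugation. Over a separable closure of $K$ we have
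\[
W=\bigoplus_{\alpha,\beta}\Hom(V_\beta,V_\alpha)\otimes U_{\alpha\beta},
\]
where $\alpha,\beta$ run over the $K$-embeddings of the fields $K_b$. The form pairs $U_{\alpha\beta}$ with $U_{\beta\alpha}$. We put $n_\alpha=\dim V_\alpha$.

Let $\cS=\otimes'_v\cS_v$ be the smooth Heisenberg representation of $W(\A_K)$, with inner product $(\ ,\ )$ and $\rho(Y)\rho(Y')=\psi(\frac12\la Y,Y'\ra)\rho(Y+Y')$. Let $\Theta$ be the theta functional. The map $\phi\mapsto\Theta(\rho(\cdot)\phi)$ identifies $\cS$ with the smooth representation induced from $W(K)$ \cite{W}. For almost all $v$ the lattice $W(\cO_v)$ is self-dual, and its invariants are spanned by a unit vector $\delta_v$. The function $(\rho(Y)\delta_v,\delta_v)$ is the characteristic function of that lattice.

We recall the Cayley form of the Weil operators (see \cite{T}). Let $g$ be a symplectic transformation over a local field with $g-1$ invertible. Put $c_g(Y)=\frac14\la(g+1)(g-1)^{-1}Y,Y\ra$ and
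\[
A(g)=|\det(g-1)|^{-1/2}\int\psi(c_g(Y))\rho(Y)\,dY .
\]
The measure is self-dual, and on each vector the integrals over large lattices stabilize. Then $A(g)$ is unitary and $A(g)\rho(Y)=\rho(gY)A(g)$. Comparing the coefficients of $\rho(0)$ gives
\begin{equation}\label{cayley}
A(g)A(g')=\gamma(c_g+c_{g'})A(gg')
\end{equation}
whenever the three operators are defined. Here $\gamma$ is the Weil index of a quadratic form composed with $\psi$.

The next result is a variant of the splitting over unitary groups \cite{Ku}. We prove it in the normalization that we need.

\begin{prop}\label{weil}
There is a smooth unitary representation $\omega$ of $M(\A_K)$ on $\cS$ with the following properties.

(1) $\omega(m)\rho(Y)\omega(m)^{-1}=\rho(mYm^{-1})$, and $\Theta\circ\omega(m)=\Theta$ for $m\in M$.

(2) For almost all $v$, the group $M(\cO_v)$ fixes $\delta_v$. Let $e\in\fm(\cO_v)$ be an idempotent of rank $r_{b,w}$ at the place $w|v$ of $K_b$, let $\tau$ be a uniformizer at $v$, and put $t=1-e+\tau e$. Then
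\[
(\omega(t)\delta_v,\delta_v)=q_v^{-h/2}\prod_{b,w}\epsilon_{b,w}^{\,r_{b,w}},\qquad h=\mathrm{rank}_{\cO_v}\ eW(\cO_v)(1-e).
\]
Here $\epsilon_{b,w}=1$ if $f=[k(w):k(v)]$ is odd. If $f$ is even, then $\epsilon_{b,w}=(-1)^{\dim U_{\alpha\beta}}$, where $\alpha$ lies over $w$ and $\beta=\Fr_v^{f/2}\alpha$.
\end{prop}

\begin{proof}
We may treat separately each Galois orbit of unordered pairs $\{\alpha,\beta\}$. If $\alpha=\beta$, the summand is $\End_{K_b}(V_b)\otimes U_b$ with $U_b$ symplectic. A Lagrangian of $U_b$ gives an $M$-stable polarization. The action by substitution in the Schr\"odinger model then has all the required properties, with no sign.

Let $\alpha\ne\beta$. Let $K'$ be the field of definition of the unordered pair, and $E$ the quadratic \'etale $K'$-algebra of its orderings. The summand is a free $E$-module of some rank $D$. Its form is the trace of a skew-hermitian form, whose Gram determinant we call $d$. An element $m$ acts by a unitary transformation $g$, and
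\[
\det\nolimits_Eg=z/\bar z,\qquad z=\det(m_\alpha)^{n_\beta\dim U_{\alpha\beta}} .
\]
Call $m$ generic if $g-1$ is invertible; general central elements are generic. The element $b(m)=d\,\bar z\det_E(g-1)$ is fixed by conjugation, so it lies in $K'$.

At a place of $K'$, let $\mathrm N$ be the norm form of $E$ and $\eta$ the associated quadratic character. A hermitian form of rank $D$ and determinant $c$ has Weil index $\gamma(\mathrm N)^D\eta(c)$, and $\gamma(\mathrm N)^2=\eta(-1)$ \cite{W}. For generic $m$ define
\[
\omega(m)=\gamma(\mathrm N)^D\,\eta(b(m))\,A(g).
\]
The form $c_g+c_{g'}$ is the hermitian form obtained from the skew-hermitian one by the operator $(g-1)^{-1}(gg'-1)(g'-1)^{-1}$. Its determinant is $d^2b(mm')/b(m)b(m')$, and $d^2=(-1)^D\mathrm N(d)$. Therefore
\[
\gamma(c_g+c_{g'})=\gamma(\mathrm N)^{-D}\eta\big(b(m)b(m')b(mm')\big).
\]
By (\ref{cayley}), $\omega(m)\omega(m')=\omega(mm')$ when all three elements are generic. The generic set is a nonempty Zariski open set, so $\omega$ extends uniquely to a representation of the local group \cite[no.~42]{W}. It is smooth because the formula is locally constant on each vector.

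Take $v$ with $q_v$ large, at which everything is unramified and unimodular. If $m\in M(\cO_v)$ is generic modulo $v$, the formula gives $\omega(m)\delta_v=\delta_v$. Such elements generate $M(\cO_v)$. To evaluate $\omega(t)$, multiply $t$ by a central unit that is generic modulo $v$. Then $c_g$ is integral, so $(A(g)\delta_v,\delta_v)=|\det(g-1)|^{-1/2}=q_v^{-h/2}$. The character $\eta$ is nontrivial only if a power of $\Fr_v$ exchanges $\alpha$ and $\beta$. This means that both lie over one place $w$ and $\beta=\Fr_v^{f/2}\alpha$. With $r=r_{b,w}$, the valuation of $b$ is then $(rn_\alpha-r(n_\alpha-r))\dim U_{\alpha\beta}$, which has the parity of $r\dim U_{\alpha\beta}$. This proves (2), and defines $\omega$ adelically.

It remains to show that a generic rational $m$ fixes $\Theta$. By the product formula for the Weil index (\cite{W}; see \cite[\S2]{LZ}), the product of the scalars $\gamma(\mathrm N)^D\eta(b(m))$ is $1$. So $\omega(m)$ is the adelic operator $A(g)$. It is unitary and normalizes $W(K)$, hence multiplies $\Theta$ by a scalar of modulus one. We show that this scalar is positive.

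The function $f(Y)=\psi(c_g(Y))\Theta(\rho(Y)\phi)$ satisfies
\[
f(Y+Y_0)=f(Y)\,\psi(\la(g-1)^{-1}Y_0,Y\ra)\qquad(Y_0\in W(K)).
\]
Integrate $f$ over a large compact open subgroup $U$. Averaging over $U\cap W(K)$ reduces the domain to $(U\cap W(K))+((g-1)^{-1}U)^\perp$. On this set $f$ is constant, equal to $\Theta(\phi)$. The scalar is thus positive, and equals $1$.
\end{proof}

\section{Existence of a Fourier coefficient}\label{s4}

\subsection{Data and their characters}
Let $L\subset\fg$ be an \'etale $F$-algebra such that each field factor $L_a$ has a single place above $Z$ and $\hat L=\hat F\otimes L$ embeds in $\fg$. Since $n<p$, all the extensions $\hat L_a/\hat F$ are tame. Let $R_L$ be the maximal order of $\hat L$, and put $\A_L=R_L(\A)$. An {\bf $L$-norm} is a norm on $V=\bigoplus V_a$ that is an orthogonal sum of norms on the $\hat L_a$-spaces $V_a$.

\begin{defn}
{\rm A {\bf datum} consists of
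\begin{itemize}
\item algebras $F=L^0\subset L^1\subset\dots\subset L^d$ as above, with $L^i=L^{i-1}[\Gamma_i]$;
\item numbers $s_1>\dots>s_d>0$ in $\frac1{n!}\mathbb Z$, such that all conjugates of $\Gamma_i$ have valuation $\ge-s_i$, and two distinct embeddings of $L^i$ that agree on $L^{i-1}$ differ on $\Gamma_i$ by an element of valuation exactly $-s_i$;
\item continuous unitary characters $\chi_i$ of $\A_{L^i}^\times/R_{L^i}^\times$, such that $\chi_i(1+c)=\psi(\mathrm{Tr}\,\Gamma_ic)$ for all $c$ of valuation $\ge s_i$.
\end{itemize}}
\end{defn}

Given the $\Gamma_i$, the $\chi_i$ always exist, since a character of a closed subgroup of an LCA group extends.

Let $\fg^i$ be the centralizer of $L^i$, and $\fn^i$ the orthogonal complement of $\fg^i$ in $\fg^{i-1}$ for the trace form. The projection $\pr_i:\fg\to\fg^i$ is a map of $\fg^i$-bimodules. Let $y$ be an $L^d$-norm. By tameness, the decomposition $\fg=\fg^d\oplus\bigoplus\fn^i$ is compatible with the filtration, and the trace pairs $\gr_t$ and $\gr_{-t}$ of each summand perfectly. Moreover $\mathrm{ad}\,\Gamma_i:\gr_t\fn^i\to\gr_{t-s_i}\fn^i$ is bijective. These statements can be checked over a tame splitting field, where $\fn^i$ is a sum of off-diagonal blocks. Hence
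\[
W=\bigoplus_i\gr_{s_i/2}\fn^i,\qquad\la Y,Y'\ra=\sum_i\tr\Gamma_i[Y_i,Y_i']
\]
is a symplectic $K$-space. Here $Y_i$ denotes the component of $Y$ in $\fn^i$.

Let $\fa$ be a multiplicatively closed lattice of $\fg^d$ with $\fg^d_{y,s_d}\subset\fa\subset\fg^d_{y,0+}$. Let $\kappa$ be a continuous character of $1+\fa(\A)$ that is trivial on $1+\fa$ and on $1+\fg^d_{y,s_d}(\A)$. For $d=0$ we read $s_d$ as a sufficiently large number. To the triple $(y,\fa,\kappa)$ we attach
\[
H=1+\fa+\sum_i\fn^i_{y,s_i/2+},\qquad J=1+\fa+\sum_i\fn^i_{y,s_i/2},
\]
\[
\theta(1+Y)=\kappa(1+\pr_dY)\prod_i\chi_i\big(\det\nolimits_{L^i}(1+\pr_iY)\big),\qquad 1+Y\in J(\A).
\]
Note that the formula for $\theta$ does not involve $y$.

\begin{lemma}\label{heis}
$H$ is a normal subgroup of the group $J$, and $J/H=W$. On $J(\A)$ one has
\begin{equation}\label{cocycle}
\theta\big((1+Y)(1+Y')\big)=\theta(1+Y)\,\theta(1+Y')\,\psi\Big(\sum_i\tr\Gamma_iY_iY_i'\Big).
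\end{equation}
In particular $(H,\theta)$ is a pair, it is normalized by $J(\A)$, and the commutator pairing on $W(\A_K)$ is $\psi(\la\ ,\ \ra)$.
\end{lemma}

\begin{proof}
The element $Y-\pr_iY$ has depth $\ge s_i/2$, and is congruent to $Y_i$ modulo greater depth. All elements in question have positive depth. So the $\fn^i$-component of $YY'$ has depth $>s_i/2$, and
\[
\pr_i(YY')\equiv\pr_iY\,\pr_iY'+\pr_i(Y_iY_i')\mod\fg^i_{y,s_i+}(\A).
\]
Thus $1+YY'\in H(\A)$. The last term has depth $\ge s_i$. It contributes $\psi(\tr\Gamma_iY_iY_i')$ to the factor with $\chi_i$, and nothing to the factor with $\kappa$.
\end{proof}

\subsection{Lowering the depth}

\begin{lemma}\label{jordan}
Let $y$ be an $L^d$-norm, $s>0$ and $A\in\fg^d_{y,-s}$. There is $\Gamma\in\fg^d$ with the following properties.

(1) Either $\Gamma=0$, or $s\in\frac1{n!}\mathbb Z$ and $(L^d[\Gamma],\Gamma,s)$ satisfies the conditions imposed on $(L^{d+1},\Gamma_{d+1},s_{d+1})$ in a datum, apart from the inequality $s<s_d$.

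(2) There are $L^d[\Gamma]$-norms $y'$ arbitrarily close to $y$ such that $A-\Gamma\in\fg^d_{y',-s+}$.
\end{lemma}

\begin{proof}
The class $\bar A$ is a homogeneous endomorphism of $\gr V$ over $\gr\hat L^d$, which is a product of graded fields. On each factor, the irreducible factors of its characteristic polynomial are homogeneous. They are separable, as their degrees are less than $p$. So there is a Jordan decomposition $\bar A=\bar A_s+\bar A_n$ into homogeneous parts.

Lift each irreducible factor to a monic polynomial over the corresponding factor of $L^d$, lifting $T$ to $T$. Let $f$ be the product of the distinct lifts. Newton's iteration, started at a lift of $\bar A_s$, converges to a lift $\Gamma$ with $f(\Gamma)=0$. For dimension reasons, the graded algebra of $\hat L^d[\Gamma]$ is $\gr\hat L^d[\bar A_s]$, which is again a product of graded fields. Hence $y$ is an $L^d[\Gamma]$-norm. The nonzero roots of $f$ have valuation $-s$ and distinct leading terms, which gives (1).

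The kernels of the powers of $\bar A_n$ form a flag of graded modules over $\gr\hat L^d[\Gamma]$. Lift a homogeneous basis adapted to this flag to an orthogonal basis over $\hat L^d[\Gamma]$. Increase the value of $y$ on each basis vector by $-j\varepsilon$, where $j$ is its position in the flag. For small $\varepsilon>0$, the resulting norm $y'$ satisfies (2).
\end{proof}

\begin{theorem}\label{exist}
For every locally integrable $\Psi\ne0$ there are a datum and an $L^d$-norm $y$ such that the pair attached to $(y,\fg^d_{y,0+},1)$ occurs.
\end{theorem}

\begin{proof}
Given a datum, call $(y,s)$ admissible if $0\le s<s_d$ and the pair attached to $(y,\fg^d_{y,s+},1)$ occurs. There are admissible $(y,s)$ for the datum with $d=0$.

Suppose that a datum has admissible $(y,s)$. Then the infimum of $s$ is attained. Indeed, after conjugation by $(\fg^d)^\times$, a minimizing sequence of norms has a common orthogonal basis and bounded values on it. So we may assume $(y_j,s_j)\to(y,s)$. The group attached to $(y,s)$ is defined by strict inequalities, hence lies in the group attached to $(y_j,s_j)$ for large $j$. By Lemma \ref{rules}(2), $(y,s)$ is admissible.

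If $s=0$ we are done. Assume $s>0$. We shall extend the datum by a term with $s_{d+1}=s$, so that it still has admissible pairs. This suffices, because the $s_i$ decrease in $\frac1{n!}\mathbb Z_{>0}$.

{\bf Step 1.} By Lemma \ref{rules}(3), the pair attached to $(y,\fg^d_{y,s},\kappa_A)$ occurs for some $A\in\fg^d_{y,-s}$, where $\kappa_A(1+Y)=\psi(\tr AY)$. Take $\Gamma$ and $y'$ from Lemma \ref{jordan}, with $y'$ so close to $y$ that
\[
\fg_{y,t+}\subset\fg_{y',t+}\subset\fg_{y',t}\subset\fg_{y,t}\qquad\text{for }t=s,\ s_1/2,\dots,s_d/2 .
\]
On $\fa=\fg^d_{y',s}$ we have $\kappa_A=\kappa_\Gamma$. By restriction, the pair $(H,\theta)$ attached to $(y,\fa,\kappa_\Gamma)$ occurs.

Let $(H',\theta')$ be attached to $(y',\fa,\kappa_\Gamma)$. Then $H\subset H'\subset J$, and $\theta'$ extends $\theta$. By Lemma \ref{rules}(3), some twist of $\theta'$ by a linear form on $H'/H\subset W$ occurs. The form on $W$ is nondegenerate, so by Lemma \ref{heis} this twist is conjugate to $\theta'$ under $J$. Hence $(H',\theta')$ occurs.

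We now write $y$ for $y'$. We have $\fg^d_{y,s}=\fg^d_{y,s'+}$ for some $0\le s'<s$. So $\Gamma\ne0$, by the minimality of $s$.

{\bf Step 2.} Extend the datum by $\Gamma_{d+1}=\Gamma$, $s_{d+1}=s$ and some $\chi_{d+1}$. Write $\fn=\fn^{d+1}$. For $s/2<t\le s$ put $\fa_t=\fg^{d+1}_{y,s}+\fn_{y,t}$. Products of elements of $\fa_t$ have depth $>s$, so $\kappa_\Gamma$ is a character of $1+\fa_t(\A)$.

We claim that the pair attached to $(y,\fa_t,\kappa_\Gamma)$, for the old datum, occurs. For $t=s$ this is Step 1. We descend through the finitely many jumps $t$. At each jump, Lemma \ref{rules}(3) shows that a twist of the desired character by a linear form on $\gr_t\fn$ occurs. Conjugate by $1+B$, with $B\in\fn_{y,s-t}$. This preserves the group and the factors with $\chi_1,\dots,\chi_d$. It multiplies $\kappa_\Gamma(1+Y)$ by $\psi(\tr[\Gamma,B]Y)$. Every linear form on $\gr_t\fn$ arises in this way, so the twist can be removed. This proves the claim.

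For $t$ slightly larger than $s/2$, we obtain the pair attached to $(y,\fg^{d+1}_{y,s},1)$ for the extended datum. Hence $(y,s')$ is admissible for the extended datum.
\end{proof}

\section{Hecke eigenvalues}\label{s5}

\subsection{Galois parameters}

\begin{defn}
{\rm A {\bf parameter} of dimension $n$ along $Z$ consists of
\begin{itemize}
\item an \'etale $F$-algebra $L=F[\lambda]=\prod L_a$, where each $L_a$ has a single place above $Z$, with residue field $K_a$, and distinct conjugates of $\lambda$ differ by elements of negative valuation;
\item a continuous character $\chi$ of $\A_L^\times/R_L^\times$, trivial on $1+\pi^N\A_L$ for some $N$;
\item semisimple $\ell$-adic representations $\sigma_a$ of the Weil groups of the $K_a$, unramified almost everywhere, of dimensions $n_a\ge 1$ with $\sum n_a[L_a:F]=n$.
\end{itemize}}
\end{defn}

Let $\Sigma\to C$ be the cover with function algebra $L$. For almost all $v\in Z$, the normalization of $\cX$ in $L$ is regular above $v$, and the reduced preimage of $Z$ is \'etale over $Z$ there. If $x$ is transversal at such a $v$, the points of $\Sigma$ over $x$ correspond bijectively to the places $w|v$ of the fields $K_a$. We denote these points by $x_w$. Let $\chi(x_w)$ be the value of $\chi$ on the idele equal to $\tau$ at $w$ and to $1$ elsewhere. For a place $w$ of $K_a$ put $n_w=n_a$ and $\sigma(\Fr_w)=\sigma_a(\Fr_w)$.

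For geometric points $\alpha\neq\alpha'$ of $\Sigma$ over $x$, put $d(\alpha,\alpha')=-\val_x(\lambda(\alpha)-\lambda(\alpha'))$, where $\val_x$ extends the normalized valuation of $k(x)$. Put $d(\alpha,\alpha)=0$. For a family $\mathbf r=(r_w)$ with $0\le r_w\le n_w$, set
\[
|\mathbf r|=\sum_wr_w[k(x_w):k(x)],\qquad D(\mathbf r)=\sum_{\alpha,\alpha'}(n_\alpha-r_\alpha)\,r_{\alpha'}\,\big(1+d(\alpha,\alpha')\big),
\]
where $n_\alpha=n_w$ and $r_\alpha=r_w$ for $\alpha$ over $x_w$.

\begin{theorem}\label{main}
Let $\Psi$ be an eigenfunction along $Z$ with eigenvalues $\beta_r(x)$. Then there are a parameter $(L,\lambda,\chi,\sigma)$ of dimension $n$ and signs $\epsilon_w=\pm1$ with the following property. For all but finitely many $v\in Z$, all $x$ transversal at $v$, and $1\le r\le n$,
\[
\beta_r(x)=\sum_{|\mathbf r|=r}q_x^{-D(\mathbf r)/2}\prod_{w|v}\big(\epsilon_w\chi(x_w)\big)^{r_w}\,\tr\wedge^{r_w}\sigma(\Fr_w).
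\]
The sign $\epsilon_w$ equals $1$ whenever $[k(w):k(v)]$ is odd.
\end{theorem}

For $r=1$ this is (\ref{intro}). The proof occupies the next three subsections.

\subsection{Descent to a function field}
Take a datum and a norm $y$ from Theorem \ref{exist}, with the groups $H\subset J$ and the character $\theta$. We drop $y$ from the notation, and let $\Lambda$ be the lattice $\{y\ge0\}$. Put
\[
L=L^d,\qquad\lambda=\sum_i\Gamma_i,\qquad\chi=\prod_i\chi_i\circ\mathrm N_{L/L^i},\qquad n_a=\dim_{\hat L_a}V_a .
\]
Two embeddings of $L$ that first differ on $L^i$ differ on $\lambda$ by an element of valuation $-s_i$. In particular $L=F[\lambda]$.

Let $P=(\fg^d_0)^\times$. We have
\[
\fm=\gr_0\fg^d=\prod_{a,c}\End_{K_a}(V_{a,c}),
\]
where $c$ runs over the values of $y$ on $V_a$ modulo $\val(\hat L_a^\times)$, and $\sum_c\dim V_{a,c}=n_a$. The space $W$ is an $\fm$-bimodule. It satisfies (\ref{bimod}), because the $\Gamma_i$ commute with $\fg^d$. So Proposition \ref{weil} applies, with $b=(a,c)$. The sign $\epsilon_{(a,c),w}$ does not depend on $c$, since shifting the norms of the source and the target by the same constant does not change the graded space of homomorphisms. We call it $\epsilon_w$.

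For $1+Y\in J(\A)$ and $m\in P(\A)$, with images $\bar Y\in W(\A_K)$ and $\bar m\in M(\A_K)$, define
\[
\varrho(1+Y)=\theta(1+Y)\,\psi\Big(-\frac12\sum_i\tr\Gamma_iY_i^2\Big)\rho(\bar Y),\qquad\varrho(m)=\chi(\det\nolimits_Lm)\,\omega(\bar m).
\]
By (\ref{cocycle}) the first formula is a representation of $J(\A)$. The two formulas agree on $1+\fg^d_{0+}(\A)$ and are compatible with conjugation. So they define a unitary representation of $P(\A)J(\A)$, in which the rational points fix $\Theta$.

For each $\xi\in X$, the function $j\mapsto u_{H,\theta}(j\xi)$ on $J(\A)$ is smooth, left invariant under $J$, and transforms by $\theta$ under $H(\A)$. Hence there is a unique $\phi(\xi)\in\cS$ with
\[
u_{H,\theta}(j\xi)=\Theta\big(\varrho(j)\phi(\xi)\big)\qquad(j\in J(\A)).
\]
By uniqueness, $\phi(j\xi)=\varrho(j)\phi(\xi)$ for $j\in J(\A)$ and for $j\in P$. For the same reason $\phi$ is an eigenfunction of (\ref{hecke}). For $m\in P(\A)$ put $\phi_m(\xi)=\varrho(m)^{-1}\phi(m\xi)$. This is again a $J(\A)$-equivariant eigenfunction.

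Choose $\xi_0$ with $\phi(\xi_0)\ne0$, and define
\[
\Phi(m)=\big(\phi_m(\xi_0),\phi(\xi_0)\big).
\]
This function is left invariant under $P$ and under $1+\fg^d_{0+}(\A)$. It is therefore a nonzero function on $M\backslash M(\A_K)$. It is right invariant under a compact open subgroup, because $\varrho$ is smooth and $\phi$ depends only on $\xi$ modulo some $\pi^N$.

\subsection{The support of the Hecke integral}
An orthogonal $\hat L$-basis of $V$, together with the normalization of $\cX$ in $L$, gives standard $\hat\cO_v$-forms of all our lattices for almost all $v$. The stalks of $\xi_0$ are standard modulo $\pi^N$ at almost all $v$. Changing $\xi_0$ by an element congruent to $1$ modulo $\pi^N$, we may assume that they are exactly standard there.

We discard finitely many $v$, so that at the remaining ones the following hold. The decompositions, perfect pairings and bijections of Section \ref{s4} persist over $\hat\cO_v$. The character $\psi$ has conductor $\cO_v$, the $\chi_i$ are trivial on the local units, and Proposition \ref{weil}(2) holds.

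Let $x$ be transversal at such a $v$. The fibre $V_x$ of $\xi_0$ at $x$ is a normed $k(x)$-space with an action of $L_x=\prod k(x_w)$. We use the symbols $\fg^i,\fn^i,\Gamma_i,L^i$ also for their specializations at $x$. For a subspace $S\subset V_x$, let $\xi_S$ be the modification of $\xi_0$.

The group $J_v=J(\hat\cO_v)$ fixes $\xi_0$. Its invariants in $\cS$ are $\delta_v\otimes\cS^v$, where $\cS^v$ is the product of the other local factors. In particular $\phi_m(\xi_0)\in\delta_v\otimes\cS^v$. We have
\begin{equation}\label{int}
\beta_r(x)\Phi(m)=\int_S\big(\phi_m(\xi_S),\phi(\xi_0)\big)\,dS,
\end{equation}
and both the integrand and the measure are invariant under $J_v$.

\begin{lemma}\label{support}
If $\phi_m(\xi_S)\ne0$, then the $J_v$-orbit of $S$ contains an $L_x$-stable subspace.
\end{lemma}

\begin{proof}
The hypothesis implies that $\theta$ is trivial on the stabilizer of $\xi_S$ in $H(\A)$. By induction on $i$, we may assume that $S$ is stable under $L^{i-1}$, and we must make it stable under $L^i$. Put $\Gamma=\Gamma_i$ and $s=s_i$.

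An orthogonal decomposition $V_x=S\oplus Q$ that is stable under $L^j$ is given by an idempotent of $\fg^j_0$. This idempotent lifts to $\fg^j_0(\hat\cO_v)$. We use the lifted decomposition to lift elements of $\Hom(S,Q)$ and $\Hom(Q,S)$. Then the stalk of $\xi_S$ is $S\oplus\tau Q$, and $1+\tau^{-1}Y$ stabilizes it for every $Y\in\Hom(Q,S)$ of positive depth.

Suppose that $\gr S$ is not stable under the leading term of $\Gamma$. Then there is $Y\in\fg^{i-1}_s\cap\Hom(Q,S)$ such that $\tr\Gamma Y$ is a unit. Consider $h=1+\tau^{-1}Y\in H(\A)$. The factors of $\theta(h)$ with $j<i$ are trivial, because $h$ is a unipotent element of $\fg^j$. Those with $j>i$ are trivial, because $s>s_j$. So $\theta(h)=\psi(\tau^{-1}\tr\Gamma Y)$. This is not $1$ after a suitable scaling of $Y$, a contradiction.

Thus $\gr S$ lifts to an $L^i$-stable subspace $S'$. Choose an $L^i$-stable orthogonal complement $Q'$. Then $S=(1+B)S'$, where $B\in\fg^{i-1}\cap\Hom(S',Q')$ has some depth $t>0$. If $B-\pr_iB$ has depth $>t$, we replace $S'$ by $(1+\pr_iB)S'$, which increases $t$. If we reach $t\ge s/2$, then $1+B$ lifts to $J_v$ and we are done.

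Otherwise we reach $t<s/2$ with $B-\pr_iB$ of depth exactly $t$. Then there is $Y\in\fn^i_{s-t}\cap\Hom(Q',S')$ such that $\tr\Gamma[B,Y]$ is a unit. The element
\[
h=(1+B)(1+\tau^{-1}Y)(1+B)^{-1}=1+\tau^{-1}\big(Y+[B,Y]-BYB\big)
\]
stabilizes $\xi_S$. It lies in $H(\A)$, since $s-t>s/2$. The factors of $\theta(h)$ with $j<i$ are trivial as before. For $j\ge i$ we have $\pr_jY=0$, while $[B,Y]$ has depth $\ge s$ and $BYB$ has depth $>s$. So $\theta(h)=\psi(\tau^{-1}\tr\Gamma[B,Y])$, and we again get a contradiction.
\end{proof}

\subsection{Evaluation of the Hecke integral}
Two $L_x$-stable subspaces lie in the same $J_v$-orbit if and only if they have the same associated graded space. Indeed $J_v$ acts trivially on $\gr V_x$, and subspaces with the same graded space are conjugate under $1+\fg^d_{0+}$. So these orbits correspond to families $\bar S$ of $k(w)$-subspaces in the fibres at $w$ of the $V_{a,c}$. Let $r_{w,c}$ be their codimensions, and put $r_w=\sum_cr_{w,c}$. The codimension of $S$ is then $|\mathbf r|$.

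For each $\bar S$ choose an $L_x$-stable orthogonal decomposition $V_x=S\oplus Q$. Lift the projection onto $Q$ to an idempotent $e\in\fg^d_0(\hat\cO_v)$, and put $t=1-e+\tau e\in P(\A)$. Then $\xi_S=t\xi_0$ and $\phi_m(\xi_S)=\varrho(t)\phi_{mt}(\xi_0)$. Therefore (\ref{int}), Lemma \ref{support} and Proposition \ref{weil} give
\begin{equation}\label{sum}
\beta_r(x)\Phi(m)=\sum_{\bar S}\vol(J_vS)\,q_x^{-h/2}\prod_w\big(\epsilon_w\chi(x_w)\big)^{r_w}\,\Phi(mt).
\end{equation}

Put $N_i=\fn^i\cap\Hom(S,Q)$ for $i\le d$. Put also $N_{d+1}=\fg^d\cap\Hom(S,Q)$ and $s_{d+1}=0$. Then $h=\sum_{i\le d}\dim_{k(v)}\gr_{s_i/2}N_i$. Let $h_0=\dim_{k(v)}\gr_0N_{d+1}$.

\begin{lemma}\label{volume}
There are real numbers $b_{a,c}$, independent of $v$, $x$ and $\bar S$, such that
\[
\vol(J_vS)\,q_x^{(h_0-h)/2}=q_x^{-D(\mathbf r)/2}\prod_{w,c}q_w^{-b_{a,c}\,r_{w,c}},
\]
where $w$ is a place of $K_a$ and $q_w=|k(w)|$.
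\end{lemma}

\begin{proof}
The lattice defining $J$ is a $\fg^d_0$-bimodule, so it is the sum of its four blocks for $S\oplus Q$. Hence the orbit $J_vS$ consists of the graphs of the elements of its block in $\Hom(S,Q)$.

This block has an orthogonal basis made of vectors of the $N_i$. Their depths lie in $[s_i/2,s_i/2+1)$ for $i\le d$, and in $(0,1]$ for $i=d+1$. Its volume is $q_x^{c(S,Q)-\sum t_j}$. Here the $t_j$ are these depths, and $c(S,Q)$ is the sum of the depths of an orthogonal basis of $\Hom(S\cap\Lambda_x,Q\cap\Lambda_x)$, where $\Lambda_x=\{y\ge0\}\subset V_x$.

Let $\mathsf B$ be the odd function of period $1$ that equals $t-\frac12$ on $(0,1)$ and vanishes at $0$. The basis vectors at the closed ends of the above intervals are counted by $h$ and $h_0$. After multiplication by $q_x^{(h_0-h)/2}$, a basis vector of $N_i$ of depth $t_j$ therefore contributes the exponent $-(s_i+1)/2-\mathsf B(t_j-s_i/2)$. Diagonalizing $L_x$ shows that $\sum_i(s_i+1)\dim N_i=D(\mathbf r)$. So the left side of the lemma is $q_x^{-D(\mathbf r)/2-b(S,Q)}$, where
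\[
b(S,Q)=\sum_j\mathsf B(t_j-s_i/2)-c(S,Q),
\]
and $i$ is the index of the space containing the $j$-th basis vector.

The function $b$ makes sense for any two normed $L_x$-modules, and is additive in each of them. It is also antisymmetric. Indeed, exchanging $S$ and $Q$ replaces each $N_i$ by its dual, so it negates the depths. For $i\le d$, the multiset of depths of $N_i$ modulo $\mathbb Z$ is invariant under translation by $s_i$, because of $\mathrm{ad}\,\Gamma_i$. Since $\mathsf B$ is odd, the sum changes sign, and so does $c(S,Q)$.

It follows that $b(S,Q)=b(V_x,Q)$. Now let $Q$ be a $k(x_w)$-line of type $c$. The spaces that enter $b(V_x,Q)$ are the specializations at $x_w$ of normed $\hat L_a$-spaces which depend only on $(a,c)$. Hence $b(V_x,Q)$ is $[k(w):k(v)]$ times a constant $b_{a,c}$. The lemma follows by additivity.
\end{proof}

We can now finish the proof of Theorem \ref{main}. For fixed $(r_{w,c})$, the sum $\sum_{\bar S}\Phi(mt)$ is a minuscule Hecke operator of $M$ at $v$, applied to $\Phi$. On a Satake parameter $(A_{w,c})$ this operator takes the value $q_x^{h_0/2}\prod\tr\wedge^{r_{w,c}}A_{w,c}$. Thus (\ref{sum}) says that a certain element of the spherical Hecke algebra kills $\Phi$, for each $x$ and $r$.

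Lemma \ref{laff} provides representations $\sigma_{a,c}$ whose Frobenius classes satisfy all these equations at once. By Lemma \ref{volume}, the equations read
\[
\beta_r(x)=\sum_{(r_{w,c})}q_x^{-D(\mathbf r)/2}\prod_w\big(\epsilon_w\chi(x_w)\big)^{r_w}\prod_c\tr\wedge^{r_{w,c}}\big(q_w^{-b_{a,c}}\sigma_{a,c}(\Fr_w)\big).
\]
Let $\sigma_a$ be the direct sum over $c$ of the $\sigma_{a,c}$, twisted by the characters $\Fr_w\mapsto q_w^{-b_{a,c}}$. Summing over the $r_{w,c}$ with given $r_w$, we obtain the formula of the theorem. \qed

\medskip

For $n=2$ the theorem takes the following form. In the second case we absorb the one-dimensional $\sigma_a$ into $\chi$.

\begin{cor}
Let $n=2$ and $p$ be odd. For every eigenfunction along $Z$, one of the following holds for all transversal $x$ above almost all $v$.

(1) $\beta_1(x)=q_x^{-1/2}\chi(x)\tr\sigma(\Fr_v)$, with $\sigma$ of dimension $2$.

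(2) There are a double cover $\Sigma\to C$ unramified along $Z$, possibly disconnected, a quasi-character $\chi$, and an integer $s\ge1$, such that $\beta_1(x)=q_x^{-(s+1)/2}(\chi(x')+\chi(x''))$ if $x$ splits into $x',x''$, and $\beta_1(x)=0$ otherwise.

(3) The double cover is ramified along $Z$, and $\beta_1(x)=0$.
\end{cor}

\section{Square integrable half-densities}\label{s6}

In this section, square integrable means square integrable in each degree. We show that Theorem \ref{main} applies to such eigenfunctions.

\subsection{Arbitrary reduction}

\begin{prop}
Suppose that the integrals $T^1_x$ define bounded operators on square integrable half-densities, for all closed points $x$. Then every square integrable half-density is locally integrable.
\end{prop}

\begin{proof}
Let $E_0$ be any bundle, and let $E$ be a stable bundle twisted by a sufficiently ample line bundle. A general map $E_0\to E$ is injective, with cokernel $\bigoplus k(x_j)$ for distinct points $x_1,\dots,x_m$. The half-density $T^1_{x_1}\cdots T^1_{x_m}|\Psi|$ is square integrable, hence integrable near $E$. The stack of such modifications is smooth over $\Bun$ by both projections. By Tonelli's theorem the pull-back of $|\Psi|$ is integrable near the point $E_0\subset E$ of this stack. So $\Psi$ is locally integrable near $E_0$.
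\end{proof}

\subsection{Good reduction}
Now let $\cX$ be smooth over $O$, let $Z$ be its special fibre, and take $\pi=\varpi$. For a finitely supported function $f$ on the set of rank $n$ bundles on $Z$, define
\[
If(E)=\sum_\cE f(\cE/\varpi\cE)\,\nu_\cE .
\]
The sum is over the models $\cE$ of $E$, up to multiplication by powers of $\varpi$. This is the lift considered in \cite{BK,BKPW}. We use the inner product $(f,f')=\sum f\bar f'/|\mathrm{Aut}|$.

\begin{theorem}\label{L2}
Suppose that $C$ has good reduction.

(1) The series $If$ converges absolutely almost everywhere and is square integrable. Every square integrable half-density is locally integrable.

(2) There is a constant $c>0$ such that $(If,If')=c\,(f,f')$ whenever $f$ is cuspidal.

(3) For every irreducible rank $n$ $\ell$-adic local system $\sigma$ on $Z$, there is a nonzero square integrable eigenfunction along $Z$ with $\beta_r(x)=q_x^{-r(n-r)/2}\tr\wedge^r\sigma(\Fr_v)$ for all transversal $x$.
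\end{theorem}

\begin{proof}
Up to a positive constant,
\begin{equation}\label{unfold}
(If,If')=\int_\fB f(\cE/\varpi)\sum_{\cE'}\overline{f'(\cE'/\varpi)}\,\frac{\nu_{\cE'}}{\nu_\cE}\,d\cE,
\end{equation}
where $\cE'\subset\cE$ runs over the models not contained in $\varpi\cE$. These correspond to lattices $\Lambda'\subset\Lambda$. The lattices in one $GL(\Lambda)$-orbit contribute an integral over $\Pi\backslash X$, where $\Pi=GL(\Lambda)\cap GL(\Lambda')$. If $U=1+\fh$ is a normal subgroup of $\Pi$ as in Section \ref{s2}, we may first average the integrand over $U\backslash U(\A)$.

(1) Let $f=f'$ be the characteristic function of a finite set. Given $\cE'\ne\cE$, let $d$ be minimal with $\varpi^d\cE\subset\cE'$. Put
\[
\cE_i=\cE\cap\varpi^{i-d}\cE',\qquad F_i=\cE_{i+1}/\varpi\cE_i,\qquad Q_i=\cE_i/\cE_{i+1}.
\]
The $\cE_i$ are reflexive, hence locally free, and $F_i,Q_i$ are nonzero bundles on $Z$ for $0\le i<d$. There are inclusions
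\[
F_{d-1}\subset\dots\subset F_0\subset\cE/\varpi,\qquad Q_0\subset\dots\subset Q_{d-1}\subset\cE'/\varpi,
\]
and $\deg F_i+\deg Q_i=\deg\cE$. Both degrees are bounded above, hence bounded. So the $F_i$ and $Q_i$ lie in a finite set of bundles.

Call the index $i$ stationary if $F_i=F_{i-1}$; then also $Q_i=Q_{i-1}$. At any other index the rank or the degree of $F_i$ drops, so the number of such indices is bounded independently of $d$. The type of the chain is the sequence of isomorphism classes of the $(F_i,Q_i)$. The number of types of length $d$ is thus bounded by a polynomial in $d$. Write $\chi(F,Q)$ for the Euler characteristic of the sheaf $\Hom(F,Q)$. By (\ref{ratio}),
\[
\nu_{\cE_{i+1}}/\nu_{\cE_i}=q^{(\chi(Q_i,F_i)-\chi(F_i,Q_i))/2}.
\]

We estimate the mass of the set of chains of a given type by induction on the length, keeping the condition that $\cE/\varpi$ lies in the support of $f$. The bundle $\cE_i/\varpi$ is an extension of $F=F_{i-1}$ by $Q=Q_{i-1}$. The next term of the chain is given by a subbundle of it, of a prescribed class. The number of choices is bounded by a constant.

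At a stationary index, the subbundle is a splitting of the extension. Let $\Lambda_j$ be the generic stalk of $\cE_j$, and average over
\[
U=1+\End\Lambda_i\cap\bigcap_{j<i}\varpi\End\Lambda_j .
\]
The group $U(\A)$ does not change $\cE_j/\varpi$ for $j<i$, nor the type of the chain up to $\cE_i$. It acts on $\cE_i/\varpi$ through $\Hom(F,Q)(\A_K)$. This action is onto. To see this, choose a basis $(e_a)$ of $\Lambda_0$ with $\Lambda_i=\bigoplus R\varpi^{m_a}e_a$, and use the maps $e_b\mapsto\varpi^{m_a}e_a$ with $m_b=0<m_a$. So the extension class is uniformly distributed in $\mathrm{Ext}^1(F,Q)$, and the average number of splittings is $q^{\chi(F,Q)}$.

Together with the ratio of the $\nu$'s, a stationary index therefore contributes the factor
\[
q^{(\chi(F,Q)+\chi(Q,F))/2}=q^{-(g-1)\,\mathrm{rk}F\,\mathrm{rk}\,Q}\le q^{-1}.
\]
Hence (\ref{unfold}) is bounded by a series $\sum_dp(d)q^{-d}$, with $p$ a polynomial. This proves the first assertion. The second follows, since $\int_\fB|u|f$ is a constant multiple of $(|\Psi|,If)$.

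(2) By (1), the expression (\ref{unfold}) converges absolutely. For $\Lambda'\ne\Lambda$, average over $U=1+\End\Lambda\cap\varpi\End\Lambda'$. The group $U(\A)$ preserves $\cE'/\varpi$ and the ratio $\nu_{\cE'}/\nu_\cE$. Its image modulo $\varpi\End\Lambda$ is the unipotent radical of a proper parabolic subgroup. So the average of $f(\cE/\varpi)$ is a constant term of $f$, which is zero. Only the term $\cE'=\cE$ remains.

(3) By \cite{La}, $\sigma$ corresponds to a nonzero unramified cusp form $f$ on $Z$. Its support is finite in each degree. Modification at $x$ commutes with change of model, so $T^r_xIf=I(T^r_xf)$ by (1) and Fubini's theorem. On functions of $\cE/\varpi$, the operator (\ref{hecke}) is $q_x^{-r(n-r)}$ times the usual Hecke operator at $v$. This gives the eigenvalues, and $If\ne0$ by (2).
\end{proof}

Combining Theorems \ref{main} and \ref{L2}, we obtain

\begin{cor}
Let $C$ have good reduction and let $p>n$. Then every square integrable eigenfunction of the Hecke operators has a parameter of dimension $n$ along every component of the special fibre of every regular model of $C$, and its eigenvalues are given by Theorem \ref{main}.
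\end{cor}

\end{document}
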